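\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\ZT}{\mathbb Z_2}
\newcommand{\I}{\mathcal I}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\Q}{\mathcal Q}
\newcommand{\CC}{\mathcal C}
\newcommand{\T}{\mathcal T}
\newcommand{\ex}{\mathbf e}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{On the stability and regularity of simplex junctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the points at which $N$ phases of an optimal partition, or of a harmonic map into a tree, meet like the faces of a regular simplex. The model for such a junction is a critical $\ZT$ eigensection on $S^{N-2}$. For $N=4$ it is the first tetrahedral eigensection of Taubes and Wu.

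We show, for every $N$, that the only eigensections at or below its eigenvalue come from translations, rotations and scalar multiples. It follows that simplex junctions of all orders are regular and survive perturbation. Regularity was known for $N\le4$. As an application, in each dimension $n\ge3$ we find an open set of metrics carrying $\ZT$ harmonic $1$-forms whose branch locus is not a submanifold. The proofs rest on infinitesimal isometries, Green's formula and representations of the symmetric group.
\end{abstract}
\maketitle

\section{Introduction}

Let $N\ge2$ and $V=\{x\in\R^N:\sum x_i=0\}$, with unit sphere $\Sp$. The cones
\[
C_i=\{x\in V: x_i>x_j\text{ for all }j\ne i\}
\]
cut $\Sp$ into the faces of a regular simplex. Let $U_i$ be the positive harmonic function on $C_i$ that vanishes on $\partial C_i$. We extend it by zero, and normalize so that permutations of the coordinates permute the $U_i$. These functions are homogeneous of a common degree $\mu=\mu_N$, with $\mu_2=1$ and $\mu_N\ge\mu_3=3/2$ for $N\ge 3$. We call $U=(U_1,\dots,U_N)$ the \textbf{simplex cone of order $N$}.

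One may regard $U$ as a harmonic map into a star with $N$ legs. One may also regard it as a two-valued function. Let $\Sigma$ be the set where at least three coordinates attain the maximum. Gluing trivial bundles over the $C_i$ by the sign $-1$ across each face gives a flat line bundle $\I$ on $V\setminus\Sigma$, and $U$ is a harmonic section of $\I$. For $N=4$ its restriction to $\Sp$ is the first tetrahedral eigensection of Taubes and Wu \cite{TW}. For related cones in higher dimensions see \cite{FMM,TW4}.

Such cones are local models in the optimal partition problem for Dirichlet eigenvalues and in the theory of harmonic maps into trees \cite{CL,CTV,GS,HHT}. In these problems the interface is smooth outside a rectifiable set of codimension two \cite{CL,Alper}. Its finer structure is understood near two singular cones. Ognibene and Velichkov \cite{OV} proved regularity near triple junctions ($N=3$), and the recent paper \cite{T} treats tetrahedral junctions ($N=4$). Five phases can meet in dimension four, six in dimension five, and so on. This leads to the following problem.

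\begin{question}
Is the interface regular near a simplex junction of every order? Does the junction survive when the problem is perturbed?
\end{question}

Both parts depend on the low spectrum of the Laplacian on $\I$. Say that an eigensection on $\Sp$ has \emph{degree} $\sigma\geq0$ if its eigenvalue is $\lambda(\sigma)=\sigma(\sigma+N-3)$, so that its $\sigma$-homogeneous extension is harmonic. Translations and rotations of $U$ give eigensections of degrees $\mu-1$ and $\mu$. Our first result is that there are no others in this range.

\begin{theorem}\label{main}
Let $N\ge3$. The finite-energy eigensections of $\I$ of degree at most $\mu$ are:
\begin{enumerate}[label=(\roman*)]
\item the sections $\partial_aU$ with $a\in V$, of degree $\mu-1$;
\item the sections $cU+LU$ with $c\in\R$ and $L\in\mathfrak{so}(V)$, of degree $\mu$.
\end{enumerate}
\end{theorem}

We state the nonlinear result for the following class. Let $u=(u_1,\dots,u_M)$ consist of nonnegative continuous $H^1$ functions on $B_1\subset\R^n$ with $u_iu_j=0$ for $i\ne j$. Put $|u|=\sum u_i$ and $\hat u_i=2u_i-|u|$. We write $u\in\mathcal S(\eta)$ if
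\begin{equation}\label{class}
\Delta_g\hat u_i\le\eta|u|\qquad(1\le i\le M)
\end{equation}
holds weakly, for a metric $g$ that is Euclidean at $0$ and has Lipschitz constant at most $\eta$. Harmonic maps into a star satisfy \eqref{class} with right side zero. After rescaling a small ball, \eqref{class} also holds for the suitably normalized ground states of a partition minimizing the sum or the maximum of the first eigenvalues \cite{CTV,HHT}.

When $n\ge N-1$ we write $\R^n=V\times\R^m\ni(x,y)$. We let $U$ be independent of $y$ and set $U_i=0$ for $i>N$.

\begin{definition}
A point $p$ is a \textbf{junction of order $k$} if, after relabelling,
\[
\|r^{-\mu_k}u(p+rA\,\cdot)-c\,U^{(k)}\|_{L^2(B_1)}=O(r^\alpha)\qquad(r\to0)
\]
for some $c,\alpha>0$ and some linear isometry $A$ from $\R^n$ to $(\R^n,g(p))$. Here $U^{(k)}$ is the simplex cone of order $k$.
\end{definition}

\begin{theorem}\label{reg}
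Let $M\ge N\ge2$ and $n\ge N-1$. There are $\epsilon,\alpha>0$ with the following property. If $u\in\mathcal S(\eta)$ and $\|u-U\|_{L^2(B_1)}+\sqrt\eta\le\epsilon$, then in $B_{1/2}$:
\begin{enumerate}[label=(\roman*)]
\item $u_i=0$ for $i>N$, and every zero of $u$ is a junction of order at most $N$;
\item the junctions of order $N$ form a $C^{1,\alpha}$ graph over $\R^m$, of norm at most $C\epsilon$;
\item the junctions of order $k$ form a $C^{1,\alpha}$ submanifold of codimension $k-1$.
\end{enumerate}
\end{theorem}

In particular the conclusions hold near any point at which one blow-up is a simplex cone. The theorem does not assume that $u$ has a junction. It produces one, and this has a consequence for gauge theory.

The deformation theory of $\ZT$ harmonic $1$-forms and spinors is developed for smooth branch loci \cite{Don,Parker}, and smoothness has been expected to hold for generic metrics. Branch loci with vertices occur for specially constructed metrics \cite{CH2}, and an index theorem for them appears in \cite{HMT}. For $1$-forms we show that vertices need not disappear when the metric is made generic.

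\begin{theorem}\label{forms}
Let $n\ge3$. The manifold $\#^{n+1}(S^1\times S^{n-1})$ has a nonempty $C^\infty$-open set of metrics, each admitting a $\ZT$ harmonic $1$-form whose branch locus contains exactly $2(n+2)$ junctions of order $n+1$. The branch locus is not a $C^1$ submanifold at these points. For $n=3$ their tangent cone is the tetrahedral cone of Taubes and Wu.
\end{theorem}

The starting point for Theorem \ref{main} is the method of Chen and He \cite{CH}. They apply infinitesimal rotations to a critical eigensection, and combine Green's formula with the representations of $S_4$. In this way they show that each critical eigenspace of the tetrahedral configuration consists of one section and its rotations. A further rigidity theorem on $S^2$ is proved in \cite{HHS}.

Their identities relate finitely many leading coefficients at the branch points. For $N\ge5$ the branch locus in $\Sp$ has positive dimension and these coefficients become functions. We therefore use the same ingredients to obtain inequalities. Translations control the standard representation of $S_N$, and a reflection positivity argument reduces the whole problem to one face. On that face a rotation field enters Green's formula as a positive comparison function.

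The form we estimate is the two-sided Dirichlet-to-Neumann form of \cite{BCCM}. The analogous stability theorem for soap bubbles is due to Milman and Xu \cite{MX}. The passage to Theorem \ref{reg} follows the usual blow-up scheme \cite{Simon}, and linearization is also the method of \cite{T}.

\section{The simplex eigensection}

This section fixes notation and collects three basic facts. Until Section \ref{sec:reg} we assume $N\ge4$. For $N=3$, sections are antiperiodic functions on a circle and Theorem \ref{main} is clear.

\subsection{Sections of finite energy}
Let $F_{ij}$ be the open face on which exactly $x_i$ and $x_j$ attain the maximum. We use the same letters for cones and for their intersections with $\Sp$. The sections of finite energy form the space
\[
\HH=\Big\{w\in\prod_i H^1(C_i\cap\Sp):\ w_i=-w_j\text{ on }F_{ij}\Big\}.
\]
The group $S_N$ acts by $(\pi w)_{\pi(i)}=w_i\circ\pi^{-1}$, and $s_{ij}$ denotes a transposition. On $\HH$, and on functions defined on subdomains of $\Sp$, we use the form
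\[
\E(w,w')=\int\nabla w\cdot\nabla w'-\lambda(\mu)\,ww',\qquad \E(w)=\E(w,w).
\]
Let $\rho$ be the difference between the largest and the third largest coordinate. For a triple $T$ of indices, let $\rho_T$ be the distance to the subspace on which those three coordinates agree.

\begin{lemma}\label{hardy}
For $w\in\HH$ we have $\int w^2/\rho^2\le C\int|\nabla w|^2$, and sections vanishing near $\Sigma$ are dense in $\HH$. The same holds for compactly supported $H^1$ sections on $V$.
\end{lemma}

\begin{proof}
Consider the set on which the mean of the coordinates in $T$ exceeds every other coordinate. It is invariant under rotation about $\{\rho_T=0\}$. Each nontrivial orbit crosses exactly three faces, so $\I$ has holonomy $-1$ along it. Wirtinger's inequality gives $\int w^2/\rho_T^2\le4\int|\nabla w|^2$ on this set.

Up to a null set, it contains the points whose three largest coordinates are those in $T$, and there $\rho$ is comparable to $\rho_T$. Summing over $T$ proves the inequality. Multiplication by a cutoff function of $\rho/\epsilon$ then proves the density.
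\end{proof}

Hence an $H^1$ section that solves the eigenvalue equation off $\Sigma$ is an eigensection, and all eigenvalues are positive.

\subsection{Infinitesimal isometries}
By symmetry and Hopf's lemma,
\[
\nabla U_i=\kappa\,(e_i-e_j)\quad\text{on }F_{ij},
\]
where $\kappa$ is a positive $S_N$-invariant function on the union of the faces. For a Killing field $X$ we therefore have
\begin{equation}\label{trace}
(XU)_i=(X_i-X_j)\,\kappa\quad\text{on }F_{ij}.
\end{equation}

\begin{lemma}\label{killing}
The sections in Theorem \ref{main} are eigensections. They span a space of dimension $\binom N2+1$.
\end{lemma}

\begin{proof}
The cone $C_i$ is convex, so $U_i$ is locally $H^2$ up to the boundary \cite[Chapter 3]{Gris}. Thus $XU\in\HH$, and $XU$ is harmonic off $\Sigma$. If $cU+XU=0$, then $X$ is tangent to every face by \eqref{trace}. A constant field with this property is zero. A skew-symmetric linear field with this property preserves each line $\R(e_i-e_j)$, so it is zero too. The dimension is therefore $(N-1)+\binom{N-1}2+1=\binom N2+1$.
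\end{proof}

The first Dirichlet eigenvalue of the cell $C_1\cap\Sp$ is $\lambda(\mu)$. So the maximum principle holds for $\Delta+\lambda(\mu-1)$ on the cell. It also holds for $\Delta+\lambda(\mu)$ on any part of the cell cut out by mirrors $\{x_k=x_l\}$. We use both facts freely.

\subsection{The Dirichlet gap}
\begin{lemma}\label{gap}
A Dirichlet eigenfunction of the cell whose degree is at most $\mu+1$ is a multiple of $U_1$.
\end{lemma}

\begin{proof}
Let $h$ be a Dirichlet eigenfunction of degree $\sigma>\mu$, extended homogeneously to $C_1$. Then $U_1$ and $h$ are Dirichlet eigenfunctions of $-\Delta+x\cdot\nabla$ with eigenvalues $\mu$ and $\sigma$. Put $\psi=h/U_1$ and $dm=U_1^2e^{-|x|^2/2}dx$. Then
\[
\int\psi\,dm=0,\qquad\int|\nabla\psi|^2dm=(\sigma-\mu)\int\psi^2dm.
\]
On a convex set the Dirichlet semigroup of this operator preserves log-concavity, by Pr\'ekopa's theorem. Hence $H=-\nabla^2\log U_1\ge0$; see \cite[\S6]{BL}. The Brascamp--Lieb inequality \cite[Theorem 4.1]{BL} gives
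\[
\int\psi^2dm\le\int\langle(1+2H)^{-1}\nabla\psi,\nabla\psi\rangle\,dm.
\]
If $\sigma\le\mu+1$, it follows that $H\nabla\psi=0$ everywhere.

For each $a$ in the interior of the dual cone, $U_1e^{-a\cdot x}$ has an interior maximum. So the image of $\nabla\log U_1$ has positive measure, and $H$ is invertible on some open set. There $\nabla\psi=0$. By analyticity $\psi$ is constant, which is a contradiction.
\end{proof}

\section{Eigensections in the standard representation}

Here we determine the low eigensections that transform like $V$. Differentiation carries them into two other representations, where their degree is too small.

\begin{lemma}\label{ground}
Let $w$ be an eigensection with eigenvalue at most $\lambda(\mu-1)$. Suppose that $w$ is odd under $s_{12}$ and invariant under the permutations of $\{3,\dots,N\}$. Then $w$ is a multiple of $\partial_{e_1-e_2}U$.
\end{lemma}

\begin{proof}
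A section with these symmetries vanishes on $F_{kl}$ and on $C_k\cap\{x_1=x_2\}$, for $k,l\ge3$. Set $\bar w=w_1$ on $C_1$ and $\bar w=-w_k$ on $C_k\cap\{x_1>x_2\}$. This identifies such sections with the $S_{N-2}$-invariant $H^1$ functions on the hemisphere $\{x_1>x_2\}$ that vanish on the sets just named. These sets do not disconnect the hemisphere. So the lowest eigenvalue is simple, and it is the only one with a nonnegative eigenfunction.

For $w=\partial_{e_1-e_2}U$, formula \eqref{trace} shows that $\bar w$ has nonnegative boundary values on $C_1$ and on each $C_k\cap\{x_1>x_2\}$. The maximum principle gives $\bar w\ge0$.
\end{proof}

\begin{proposition}\label{standard}
Let $W:V\to\HH$ be an equivariant linear map whose values are eigensections of degree $\sigma\le\mu$. Then $W(a)=c\,\partial_aU$ for a constant $c$.
\end{proposition}

\begin{proof}
Extend the values of $W$ homogeneously, and view $W$ as an invariant $\I$-valued $1$-form with harmonic coefficients. If $a$ is tangent to $F_{ij}$, then $W(a)$ is invariant under $s_{ij}$ and so vanishes on $F_{ij}$. Thus the tangential part of $W$ is zero on every face.

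We first show that $\dv W=0$. Let $\psi$ be an $S_{N-1}$-invariant Dirichlet eigenfunction of the cell with eigenvalue $\lambda'$, extended to an invariant section. Put $\Psi=\zeta(|x|)\psi$ with $0\le\zeta\in C_c^\infty(0,\infty)$, $\zeta\neq0$. By convexity the components of $\nabla\Psi$ are $H^1$ sections. The identity
\[
\int\dv W\,\dv\Phi=\int\sum_{a,b}\partial_aW_b\,\partial_b\Phi_a
\]
holds for $\Phi$ compactly supported off $\Sigma$. By Lemma \ref{hardy} it holds for $\Phi=\nabla\Psi$. In that case the right side is $\sum_b\int\nabla W_b\cdot\nabla\partial_b\Psi=0$. Separating variables gives
\[
\big(\lambda(\sigma-1)-\lambda'\big)\int_{\Sp}\psi\,\dv W=0.
\]
Since $\lambda(\sigma-1)<\lambda(\mu)\le\lambda'$ and $\dv W$ is invariant, we obtain $\dv W=0$.

Next let $\omega=dW$. On each cone $C_i$ this form is closed and coclosed, is locally in $L^2$, and has zero tangential trace. We use Mitrea's theorem \cite{Mit}: on a bounded convex domain, a form with $\omega,d\omega,d^*\omega\in L^2$ and zero tangential trace lies in $H^1$. After a radial cutoff, it shows that the coefficients of $\omega$ lie in $\HH$. Each is zero or an eigensection with eigenvalue $\lambda(\sigma-1)\le\lambda(\mu-1)$.

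Let $a_i$ be the projection of $e_i$ to $V$. Lemma \ref{ground} shows that $\omega(a_1,a_2)$ is a multiple of $\partial_{e_1-e_2}U$. But $\omega(a_1,a_2)$ lies in the isotypic component of the irreducible representation $\Lambda^2V$, and $\Lambda^2V\not\cong V$. So it vanishes, and $\omega=0$ by equivariance.

Finally put $h=W(x)$, the contraction with the radial field. Then $dh=(\sigma+1)W$, so $h$ is harmonic. It is invariant, vanishes on the faces and has degree $\sigma+1\le\mu+1$. By Lemma \ref{gap} it is a multiple of $U$.
\end{proof}

\section{Finite group representations and the face form}

We now bound $\E$ from below by a sum of forms on the individual faces. We then show that each of these is positive under one linear condition.

\subsection{Reduction to one face}
Write $C=C_1\cap\Sp$ and $F=F_{12}\cap\Sp$, and let $\partial_\nu$ be the outward normal derivative. A \emph{solution} means an $H^1$ solution of $\Delta f+\lambda(\mu)f=0$. The Dirichlet form $\E$ on $H^1_0(C)$ is nonnegative. So a solution on $C$ minimizes $\E$ among functions with its boundary values.

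Let $\T$ be the space of traces on $F$ of those functions in $H^1(C)$ that vanish on the other faces. The \emph{flux} of $\phi\in\T$ is $\int_F\phi\kappa$. Let $\T_0$ be the subspace of zero flux. By the Fredholm alternative, each $\phi\in\T_0$ has a unique extension $P\phi\perp U_1$ that is a solution and vanishes on the other faces. For $k\ge3$ define symmetric forms on $\T_0$ by
\[
\CC_k(\phi,\psi)=-\E(P\phi,s_{2k}P\psi),\qquad\Q(\phi)=2\E(P\phi)-\sum_{k\ge3}\CC_k(\phi).
\]
The form $\Q$ is invariant under the group $S_{N-2}$ permuting $\{3,\dots,N\}$. It therefore makes sense on every face.

\begin{lemma}\label{rp}
Each $\CC_k$ is positive semidefinite.
\end{lemma}

\begin{proof}
Let $f=P\phi$ and $s=s_{2k}$. The function $\operatorname{sign}(x_2-x_k)(f-sf)$ lies in $H^1(C)$. It has the same energy as $f-sf$, and the same boundary values as the solution $f+sf$. Hence $4\CC_k(\phi)=\E(f-sf)-\E(f+sf)\ge0$.
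\end{proof}

For $w\in\HH$ put $\phi_{ij}=w_i|_{F_{ij}}=-\phi_{ji}$. These traces belong to $\T$. To see this for $\phi_{12}$, multiply $w_1$ by
\[
\chi=\Big(1-\frac{x_1-x_2}{\min_{k\ge3}(x_1-x_k)}\Big)_+.
\]
This function is $1$ on $F$ and $0$ on the other faces, and $|\nabla\chi|\le C/\rho$. Lemma \ref{hardy} gives $\chi w_1\in H^1(C)$.

\begin{proposition}\label{reduction}
If every $\phi_{ij}$ has zero flux, then
\[
\E(w)\ge\sum_{i<j}\Q(\phi_{ij}).
\]
Equality holds if each $w_i$ is a solution and $\phi_{ij}=(a_i-a_j)\phi$, where $a\in V$ and $\phi\in\T_0$ is $S_{N-2}$-invariant.
\end{proposition}

\begin{proof}
Replace each $w_i$ by the sum of the extensions of its $N-1$ traces. This does not increase $\E$. Now expand. The diagonal terms contribute $2\E(P\phi_{ij})$ for each face.

We group the cross terms by triples of cells. For the triple $\{1,2,3\}$, consider the following elements of $\T_0$:
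\[
\beta_1=\phi_{12},\qquad\beta_2=\phi_{23}\circ s_{13},\qquad\beta_3=\phi_{31}\circ s_{23}.
\]
Since $s_{12}$ fixes $F$ pointwise, all identifications of the three faces by elements of $S_3$ are consistent. Using $\phi_{ji}=-\phi_{ij}$, the cross terms in the cells $1$, $2$, $3$ are $2\CC_3(\beta_1,\beta_3)$, $2\CC_3(\beta_1,\beta_2)$ and $2\CC_3(\beta_2,\beta_3)$. Their sum is
\[
\CC_3(\beta_1+\beta_2+\beta_3)-\CC_3(\beta_1)-\CC_3(\beta_2)-\CC_3(\beta_3).
\]
Discard the first term by Lemma \ref{rp}, and sum over all triples. In the stated case of equality, $\beta_1+\beta_2+\beta_3=0$ for every triple.
\end{proof}

\subsection{Invariant boundary values}
\begin{lemma}\label{invariant}
If $0\ne\phi\in\T_0$ is $S_{N-2}$-invariant, then $\Q(\phi)>0$.
\end{lemma}

\begin{proof}
Consider $\E$ on the multiplicity space $\operatorname{Hom}_{S_N}(V,\HH)$. By Proposition \ref{standard}, it is nondegenerate there and has exactly one negative direction. The map $a\mapsto(a_iU_i)_i$ is a nonzero null vector.

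Let $w^a$ be the sum of the extensions of the traces $(a_i-a_j)\phi$. The map $a\mapsto w^a$ is equivariant. Because $\phi$ has zero flux, Green's formula shows that this map is $\E$-orthogonal to the null vector. It is not proportional to the null vector, since $\phi\ne0$. A form of Lorentzian signature is positive on such vectors. The case of equality in Proposition \ref{reduction} now gives
\[
0<\E(w^a)=\Q(\phi)\sum_{i<j}(a_i-a_j)^2\qquad(a\ne0).\qedhere
\]
\end{proof}

\subsection{Odd boundary values}
Let $C^+$ and $F^+$ be the parts of $C$ and $F$ where $x_3>x_4$. Suppose that $\phi\in\T$ is odd under $s_{34}$. Then $\phi$ has zero flux and $P\phi$ is odd. So is the solution
\[
Z\phi=\sum_{k\ge3}s_{2k}P\phi,
\]
which vanishes on $F$. Define $K\phi=-\partial_\nu Z\phi$ on $F^+$. When $\psi$ is odd, smooth and compactly supported on $F^+$, Green's formula gives
\begin{equation}\label{green}
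\sum_{k\ge3}\CC_k(\phi,\psi)=2\int_{F^+}\psi\,K\phi.
\end{equation}
In particular $K$ is symmetric on such functions.

\begin{lemma}\label{positive}
If $\phi\ge0$ on $F^+$, then $K\phi\ge0$.
\end{lemma}

\begin{proof}
The maximum principle gives $f=P\phi\ge0$ on $C^+$. For $k\ge5$ the reflection $s_{2k}$ preserves $C^+$, so $s_{2k}f\ge0$ there.

It remains to treat $v=s_{23}f+s_{24}f$. We work on $\Omega=C\cap\{x_2>x_3>x_4\}$, whose boundary contains $F^+$. On the wall $x_3=x_4$ we have $v=0$, because $v$ is odd. On the wall $x_2=x_3$ we have $s_{23}f=f\ge0$. On that wall $s_{24}f=0$, because it is a value of $f$ at a point whose third and fourth coordinates agree. The rest of $\partial\Omega$ lies in the faces $F_{1k}$ with $k\ne3,4$, where $v=0$. Hence $v\ge0$ on $\Omega$.

Thus $Z\phi\ge0$ near $F^+$ and $Z\phi=0$ on $F^+$, which gives the sign of the normal derivative.
\end{proof}

The comparison function comes from the infinitesimal rotation
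\[
L=(x_3-x_4)(\partial_1-\partial_2)-(x_1-x_2)(\partial_3-\partial_4).
\]
Put $\phi_0=(x_3-x_4)\kappa$. By \eqref{trace} this is half the trace of $LU_1$ on $F$, so $\phi_0\in\T$.

\begin{lemma}\label{rotation}
On $F^+$ we have $2\partial_\nu P\phi_0-K\phi_0>0$.
\end{lemma}

\begin{proof}
Let $f=2P\phi_0+Z\phi_0$. Both $f$ and $LU_1$ are solutions, and both are odd under $s_{34}$. On the faces that meet $\partial C^+$ their boundary values, divided by $\kappa$, are as follows.
\[
\begin{array}{c|c|c|c}
&F_{12}&F_{13}&F_{1k}\ (k\ge5)\\\hline
f&2(x_3-x_4)&x_2-x_4&x_3-x_4\\
LU_1&2(x_3-x_4)&2x_1-x_2-x_4&x_3-x_4
\end{array}
\]
So $f-LU_1$ equals $-2(x_1-x_2)\kappa<0$ on $F_{13}$, and vanishes on the rest of $\partial C^+$. It is therefore negative in $C^+$. Hopf's lemma gives $\partial_\nu(f-LU_1)>0$ on $F^+$.

The section $LU$ is smooth across $F$ and odd under $s_{12}$. In a local trivialization of $\I$ it is thus an even function across $F$. Hence $\partial_\nu LU_1=0$ on $F$, and $\partial_\nu f>0$ on $F^+$.
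\end{proof}

\begin{lemma}\label{odd}
If $0\ne\phi\in\T$ is odd under $s_{34}$, then $\Q(\phi)>0$.
\end{lemma}

\begin{proof}
Suppose first that $\phi$ is smooth and compactly supported on $F^+$. The solution $P\phi_0$ is positive on $C^+\cup F^+$. Picone's identity therefore gives
\[
\E(P\phi)\ge2\int_{F^+}\frac{\phi^2}{\phi_0}\,\partial_\nu P\phi_0.
\]
Choose a cutoff $0\le\zeta\le1$, compactly supported in $F^+$ and equal to $1$ on the support of $\phi$. By Lemma \ref{positive}, the Cauchy--Schwarz inequality holds for $K$:
\[
(K\phi)^2\le K(\zeta\phi_0)\,K(\phi^2/\phi_0).
\]
Using Cauchy--Schwarz once more, then the symmetry and positivity of $K$, we get
\[
\int_{F^+}\phi K\phi\le\int_{F^+}\frac{\phi^2}{\phi_0}K(\zeta\phi_0)\le\int_{F^+}\frac{\phi^2}{\phi_0}K\phi_0.
\]
Together with \eqref{green}, these estimates yield
\[
\Q(\phi)\ge2\int_{F^+}\frac{\phi^2}{\phi_0}\big(2\partial_\nu P\phi_0-K\phi_0\big).
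\]
The weight is positive by Lemma \ref{rotation}. Such $\phi$ are dense in the odd part of $\T$ for the trace norm, and $\Q$ is continuous in this norm. Fatou's lemma extends the inequality to all odd $\phi$.
\end{proof}

\subsection{The low spectrum}
\begin{proof}[Proof of Theorem \ref{main}]
We first show that $\Q$ is positive definite on $\T_0$. The isotypic components of $S_{N-2}$ are $\Q$-orthogonal, and Lemma \ref{invariant} covers the trivial one. On any other component, the central element $\sum_{3\le k<l}\frac12(1-s_{kl})$ acts as a positive scalar $c$. Hence
\[
c\,\Q(\phi)=\sum_{3\le k<l}\Q\big(\tfrac12(1-s_{kl})\phi\big),
\]
which is positive for $\phi\ne0$ by Lemma \ref{odd}.

Let $\mathcal W$ be the span of the eigensections of degree at most $\mu$. Suppose that $w\in\mathcal W$ has zero flux on each of the $\binom N2$ faces. Proposition \ref{reduction} gives
\[
0\ge\E(w)\ge\sum_{i<j}\Q(\phi_{ij})\ge0.
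\]
So $w$ vanishes on all faces and has degree $\mu$. Thus $w_i=t_iU_i$, and smoothness across the faces forces the $t_i$ to agree. It follows that $\dim\mathcal W\le\binom N2+1$. Lemma \ref{killing} finishes the proof.
\end{proof}

In the language of spectral partitions, the simplex partition is Courant-sharp for $\I$.

\begin{corollary}
Let $D_1,\dots,D_N$ be disjoint nonempty open subsets of $\Sp\setminus\Sigma$, over each of which $\I$ is trivial. Then $\max_i\lambda_1(D_i)\ge\lambda(\mu)$.
\end{corollary}

\begin{proof}
Their ground states span an $N$-dimensional subspace of $\HH$. By Theorem \ref{main}, the $N$-th eigenvalue is $\lambda(\mu)$. Apply the min-max principle.
\end{proof}

\section{Regularity of junctions}\label{sec:reg}

In this section we deduce Theorem \ref{reg}. We allow all $N\ge2$ and keep the notation $\Sigma$ for $\Sigma\times\R^m$. This set has zero capacity. We call $\{0\}\times\R^m$ the \emph{spine}. The distance in the star is $|u-v|=\sum|u_i-v_i|$, and the \emph{excess} of $u\in\mathcal S(\eta)$ is
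\[
\ex(u)=\|u-U\|_{L^2(B_1)}+\sqrt\eta.
\]

\subsection{Linearization}
\begin{lemma}\label{jacobi}
Let $w$ be a locally $H^1$ harmonic section of $\I$ on $V\times\R^m$, homogeneous of degree at most $\mu$. Then $w=cU+XU$ for a constant $c$ and a Killing field $X$ of $\R^n$.
\end{lemma}

\begin{proof}
For $N=2$ this is the statement for harmonic functions, so let $N\ge3$. By difference quotients, the $y$-derivatives of $w$ are again locally $H^1$ harmonic sections. Their norms are subharmonic, hence locally bounded, so those of negative degree vanish. Thus $w$ is a polynomial in $y$.

Its leading coefficients are homogeneous harmonic sections on $V$. By Theorem \ref{main} their degree is at least $\mu-1$. So $w$ has degree at most one in $y$, and the linear terms have the form $y_l\partial_aU$. These come from rotations of $\R^n$. Subtract them and apply Theorem \ref{main} again.
\end{proof}

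\begin{lemma}\label{sup}
If $\ex(u)$ is small, then $\sup_{B_{3/4}}|u-U|\le C\ex(u)$.
\end{lemma}

\begin{proof}
Near a point outside $\Sigma$, at most two components $U_i,U_j$ are nonzero, and $\ell=U_i-U_j$ is harmonic. Checking each leg in turn shows that
\[
D:=|u-U|=\max(\ell-\hat u_i,\ -\ell-\hat u_j)
\]
there. The gradient of $U$ is bounded on $B_2$, by convexity of the cells. Interior estimates then give $|\Delta_g\ell|\le C\eta(1+\sum_T\rho_T^{-1})$. By \eqref{class},
\[
\Delta_gD\ge-\eta D-C\eta\Big(1+\sum_T\rho_T^{-1}\Big)\quad\text{off }\Sigma.
\]
For small $\eta$ we have $\Delta_g\rho_T\ge1/(4\rho_T)$ and $\Delta_g(|x|^2+|y|^2)\ge1$. So for a suitable $C'$ the nonnegative function
\[
D+C'\eta\Big(|x|^2+|y|^2+\sum_T\rho_T\Big)
\]
is an $H^1$ subsolution of $\Delta_g+\eta$ off $\Sigma$, and hence in $B_1$. Local boundedness of subsolutions proves the lemma.
\end{proof}

\begin{lemma}\label{decay}
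There are $\theta,\alpha\in(0,1)$ and $C$ with the following property. If $\ex(u)$ is small, there are a constant $c$ and an affine map $\Theta$ with $|c-1|+|\Theta-\mathrm{id}|\le C\ex(u)$ such that
\[
u'(z)=c^{-1}\theta^{-\mu}u(\Theta(\theta z))
\]
belongs to some $\mathcal S(\eta')$ and satisfies $\ex(u')\le\theta^\alpha\ex(u)$. We may precompose $\Theta$ with any translation of size $O(\ex(u))$ along the spine.
\end{lemma}

\begin{proof}
Let $u^k\in\mathcal S(\eta_k)$ be any sequence with $0<\epsilon_k=\ex(u^k)\to0$. Note that $\eta_k=o(\epsilon_k)$. On $C_i\times\R^m$ put $w_i^k=(\hat u_i^k-U_i)/\epsilon_k$. By Lemma \ref{sup} these functions are uniformly bounded on $B_{3/4}$.

On compact subsets of the open cell, only $u_i^k$ is nonzero for large $k$. There \eqref{class} gives $|\Delta_gu_i^k|\le C\eta_k$. So a subsequence of $w_i^k$ converges locally uniformly to a harmonic function $w_i$.

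Near a point of $F_{ij}\times\R^m$ put $\ell=U_i-U_j$ and $R^k=\sum_{l\ne i,j}u_l^k$. The function $R^k$ is $O(\epsilon_k)$ and is supported where $|\ell|\le C\epsilon_k$. Its $L^1$ norm is therefore $O(\epsilon_k^2)$. We have
\[
u_i^k-u_j^k=\hat u_i^k+R^k=-\hat u_j^k-R^k.
\]
By \eqref{class}, any weak limit of $(u_i^k-u_j^k-\ell)/\epsilon_k$ is both superharmonic and subharmonic. It equals $w_i$ on one side of the face and $-w_j$ on the other.

Thus $w$ is a bounded harmonic section off $\Sigma$. Since $\Sigma$ has zero capacity, $w$ is locally $H^1$ and weakly harmonic. Expand $w$ in homogeneous sections. The spectrum on the unit sphere is discrete, so Lemma \ref{jacobi} gives $\gamma>0$ and a bounded pair $(c_0,X)$ with
\[
\|w-c_0U-XU\|_{L^2(B_r)}\le Cr^{n/2+\mu+\gamma}\qquad(r\le\tfrac12).
\]
Here $\gamma$ and $C$ do not depend on the sequence.

Let $U^k=(1+\epsilon_kc_0)\,U\circ\exp(\epsilon_kX)$. Then $|u^k-U^k|/\epsilon_k$ is bounded and converges almost everywhere to $|w-c_0U-XU|$. Take $c=1+\epsilon_kc_0$ and $\Theta=\exp(-\epsilon_kX)$. Correct the linear part of $\Theta$ by $O(\eta_k)$, so that the new metric is Euclidean at $0$. Then $\eta'\le2\theta\eta_k$, and for large $k$
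\[
\ex(u')\le C(\theta^\gamma+\theta^{1/2})\,\epsilon_k.
\]
Fix $\alpha<\min(\gamma,\frac12)$, and then fix $\theta$ small. The lemma follows by contradiction. The last assertion holds because $U$ is invariant along the spine.
\end{proof}

\subsection{The strata}
We shall use one fact about the model itself. Suppose that $q$ lies in the closures of exactly $k\ge2$ cells. Then the rescalings of $U$ at $q$, normalized in $L^2$, converge to a simplex cone of order $k$. Indeed, by the boundary Harnack principle, a Lipschitz cone has only one positive harmonic function vanishing on its boundary, up to a factor. The $k$ factors agree by symmetry.

\begin{proof}[Proof of Theorem \ref{reg}]
Write $\ex=\ex(u)$ and fix $|y|\le3/4$. Apply Lemma \ref{decay} repeatedly, starting from the ball of radius $1/8$ about $(0,y)$. Use the translations along the spine to keep all centres in $V\times\{y\}$. After $k$ steps the excess is $O(\theta^{k\alpha}\ex)$, so the centres, amplitudes and linear parts converge geometrically. We obtain a point $p(y)\in V\times\{y\}$, a constant $c$ and a linear map $A$. They lie within $C\ex$ of $(0,y)$, $1$ and the identity, and
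\begin{equation}\label{rate}
\|c^{-1}r^{-\mu}u(p(y)+rA\,\cdot)-U\|_{L^2(B_1)}\le C\ex\,r^\alpha\qquad(r\le\tfrac1{16}).
\end{equation}
So $p(y)$ is a junction of order $N$.

Take two such points at a small distance $r$. By \eqref{rate}, their models differ by $O(\ex\,r^{\mu+\alpha})$ in the mean on a ball of radius $4r$ about either point. A model vanishes to exactly first order along its open faces. So the hyperplanes carrying corresponding faces are $O(\ex\,r^{1+\alpha})$ apart in this ball. The same is true of the two spines, which are the intersections of these hyperplanes. Hence $\Gamma=\{p(y)\}$ is a $C^{1,\alpha}$ graph of norm $O(\ex)$.

We treat the points outside $\Gamma$ by induction on $N$. Let $\mathcal K\subset B_{3/4}$ be compact and disjoint from the spine. We claim that, if $\ex$ is small enough, then near $\mathcal K$ we have $u_i=0$ for $i>N$, and every zero of $u$ is a junction of order less than $N$.

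Near a point of an open cell this follows from Lemma \ref{sup}. Any other point of $\mathcal K$ has a small ball on which $U$, once normalized, is close to a simplex cone of lower order. For small $\ex$ the same holds for $u$, and the induction hypothesis applies. Finitely many such neighbourhoods cover $\mathcal K$, which proves the claim.

Apply the claim to $u$ itself with $\mathcal K=\overline B_{1/2}\cap\{|x|\ge10^{-2}\}$. For any remaining point $z=(x,y)\in B_{1/2}\setminus\Gamma$, apply it to the rescaling in \eqref{rate} with $r=3|z-p(y)|$. In these coordinates $z$ lies in a fixed compact set disjoint from the spine. This proves (i) and (ii). Part (iii) follows by applying (ii) near each junction of order $k$, with $k$ in place of $N$.
\end{proof}

\section{Variation of the metric}

This section proves Theorem \ref{forms}. A \emph{$\ZT$ harmonic $1$-form} is a closed and coclosed $1$-form $v$, with values in a flat Euclidean line bundle over the complement of a closed set $\mathcal Z$. One requires that $\nabla v\in L^2$, and that $|v|$ extend to a H\"older continuous function vanishing on $\mathcal Z$. Its branch locus consists of the points of $\mathcal Z$ near which the bundle is nontrivial. The link between these forms and harmonic maps into trees is studied in \cite{HWZ}.

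We use the following results of Gromov and Schoen \cite{GS}. A map from a closed manifold into a finite metric graph is homotopic to an energy minimizer. The minimizer is Lipschitz, with a constant controlled by its energy and the metric. Convex functions of its lift to the universal covers are subharmonic. If it has order at least $3/2$ at $p$, then its oscillation on $B_r(p)$ is at most $Cr^{3/2}$, with $C$ independent of $p$.

\subsection{A symmetric example}
Take the simplex partition of $S^n$ into $n+2$ cells, and remove a small ball about the centre of each cell. Change the metric near the boundary spheres, respecting the symmetry, so that it is a product there. The double is $Y=\#^{n+1}(S^1\times S^{n-1})$, with a smooth metric $g_0$.

On each punctured cell, let $h$ be the harmonic function equal to $1$ on the boundary sphere and to $0$ on the faces. Let $G$ be the graph with two vertices joined by $n+2$ edges of length $2$. Define $u^0:Y\to G$ by sending the two copies of the $i$-th cell to the $i$-th edge, at distance $h$ from the first and the second vertex respectively.

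This map induces an isomorphism of fundamental groups. By odd reflection, away from the points where three cells meet, it is locally a harmonic function with values in a geodesic. Its normalized rescalings at each preimage of a vertex converge to a simplex cone, by the argument of the previous subsection. The order of this cone is $n+1$ at exactly $2(n+2)$ points, and is smaller elsewhere.

\subsection{Nearby metrics}
For a metric $g$, let $u^g$ be an energy minimizer homotopic to $u^0$.

\begin{lemma}\label{converge}
If $g\to g_0$ smoothly, then $u^g\to u^0$ uniformly.
\end{lemma}

\begin{proof}
Lift to equivariant maps into the tree $\widetilde G$. These are uniformly Lipschitz. The group acts freely and cocompactly on $\widetilde G$ and is not cyclic, so the images of a base point stay bounded. Let $u$ be a subsequential limit. Convex functions of $u$ are subharmonic for $g_0$.

The function $D=\dist(u,u^0)$ descends to $Y$. Suppose that $u^0$ is locally a harmonic function $\ell$ with values in a complete geodesic. Let $b_\pm$ be the Busemann functions of this geodesic, normalized to equal $\mp\ell$ on the image of $u^0$. Then
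\[
D=\max(b_+\circ u+\ell,\ b_-\circ u-\ell)
\]
is subharmonic. The remaining points form a set of zero capacity. So $D$ is subharmonic on $Y$, and hence constant.

Suppose that $D>0$. Take a point where exactly three cells meet, and let $o$ be its image under $u^0$. Near this point $u$ stays in one component of $\widetilde G\setminus\{o\}$. At least two of the three cells are mapped by $u^0$ outside that component. On their union $D=\dist(u,o)+h$. The first term is subharmonic, and $\Delta h$ is a nonzero positive measure on their common face. This contradicts the constancy of $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{forms}]
Cover the preimage of the vertices under $u^0$ by finitely many half-radius balls, such that on each full ball the normalized $u^0$ satisfies the hypothesis of Theorem \ref{reg} with strict inequality. We may arrange that the models of order $n+1$ are used on $2(n+2)$ disjoint balls.

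Near a vertex of $G$, the map $u^g$ takes values in a star and satisfies \eqref{class}, because $-\hat u_i$ is a convex function on the star. By Lemma \ref{converge}, Theorem \ref{reg} applies to $u^g$ on the same balls for all $g$ near $g_0$, after small linear changes of coordinates. Outside the half-radius balls, $u^g$ avoids the vertices. So every preimage of a vertex is a junction, and exactly $2(n+2)$ of them have order $n+1$.

Let $\mathcal Z$ be the closed set of junctions of order at least $3$. Off $\mathcal Z$ the map $u^g$ is locally a harmonic function with values in a geodesic. So $v=\pm du^g$ is a closed and coclosed form with values in a flat line bundle. The holonomy around the junctions of order $3$ is $-1$, and these are dense in $\mathcal Z$. Hence $\mathcal Z$ is the branch locus.

The order of $u^g$ on $\mathcal Z$ is at least $3/2$. The oscillation bound and interior estimates give
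\[
|v|\le C\dist(\cdot,\mathcal Z)^{1/2},\qquad|\nabla v|\le C\dist(\cdot,\mathcal Z)^{-1/2}.
\]
So $|v|$ is H\"older continuous and vanishes on $\mathcal Z$. Multiply the Bochner formula for $|v|^2$ by $\chi(|v|^2)$, where $0\le\chi\le1$ is nondecreasing and vanishes near $0$. Integration gives $\int\chi(|v|^2)|\nabla v|^2\le C\int|v|^2$. Letting $\chi$ increase to $1$ shows that $\nabla v\in L^2$.

Finally, at a junction of order $n+1$, apply Theorem \ref{reg} to the rescalings in \eqref{rate}. It shows that the rescalings of $\mathcal Z$ converge to $\Sigma$. Since $n+1\ge4$, this cone is not a linear subspace. So $\mathcal Z$ is not a $C^1$ submanifold there.
\end{proof}

We end with three remarks on the scope of these results.
\begin{enumerate}[label=(\roman*)]
\item Theorem \ref{main} gives the stability of the simplex partition for every $N$. It does not show that this partition minimizes the largest eigenvalue among all $N$-partitions of $S^{N-2}$.
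\item Theorem \ref{forms} concerns $1$-forms. It makes no claim about $\ZT$ harmonic spinors, and it does not exclude other $1$-forms with smooth branch locus for the same metrics.
\item A Sperner-type argument already suggests that all $N$ phases must keep meeting after a perturbation. Theorem \ref{main} is what makes the meeting set a smooth manifold with the same tangent cone.
\end{enumerate}

\end{document}
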